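\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[hidelinks]{hyperref}
\usepackage{thm-restate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\out}{\mathrm{out}}

\title{Near-Optimal Binary Codes for List Decoding\\ from Errors and Erasures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit \emph{binary} codes that can be list decoded in polynomial time after an adversary erases all but an $\eps$-fraction of the bits and flips a $(\frac12-\gamma)$-fraction of the rest. The list-decoding capacity of this channel is $\Theta(\eps\gamma^2)$. For every $\delta>0$, our codes have rate $\eps^{1+\delta}\gamma^{\poly(1/\delta)}$ and constant list size, so the rate is the capacity raised to the power $1+o(1)$ whenever $\gamma=\eps^{o(1)}$. For every fixed $\gamma$ we obtain rate $\eps/\poly\log(1/\eps)$ with list size $\poly\log(1/\eps)$. Earlier explicit binary codes of constant rate, obtained by concatenation or from the Johnson bound, had rate at most about $\eps^2$. As a consequence we get two-source extractors that pass the square-root barrier, with small error, when the second source has only $\log k+O(1)$ bits and the first has $k$.

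Each bit of our code is a Boolean function of the bits of several concatenated codes, whose blocks are laid out on a high-dimensional expander. The function is a \emph{combiner}: it is bounded by polynomials of low degree, yet it stays nearly unbiased when many more inputs than that degree are fixed. The decoder works on the monomials of these polynomials, each of which can be decoded inside the link of a single vertex.
\end{abstract}

\section{Introduction}

A binary \emph{error-correcting code} is a map $C:\{0,1\}^k\to\{\pm1\}^n$, and its \emph{rate} is $k/n$. A codeword can be damaged in two ways. An \emph{erasure} replaces a bit by the symbol $\bot$, so that the receiver knows where information was lost. An \emph{error} flips a bit without notice. One wants codes that have high rate, withstand much damage of both kinds, and can be encoded and decoded efficiently.

\paragraph{List decoding.}
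When the damage is heavy, the message is no longer determined, and the decoder is asked for a short list that contains it. For a received word $w\in\{+1,-1,\bot\}^n$, let $T(w)$ be the set of unerased positions. A message $x$ is \emph{$\gamma$-consistent} with $w$ if $C(x)$ differs from $w$ on at most a $(\frac12-\gamma)$-fraction of $T(w)$, that is,
\begin{equation}\label{eq:consistent}
\sum_{y\in T(w)} w_y\, C(x)_y\ \ge\ 2\gamma\,|T(w)|.
\end{equation}
The code is \emph{$(\eps,\gamma,L)$-list decodable} if at most $L$ messages are $\gamma$-consistent with any $w$ that has $|T(w)|\ge\eps n$. Errors alone correspond to $\eps=1$, and erasures alone to $\gamma=\frac12$.

With lists of constant size, the rate is at most $\eps(1-h(\frac12-\gamma))+o(1)=O(\eps\gamma^2)$, where $h$ is the binary entropy function. A random code has rate $\Omega(\eps\gamma^2)$ with $L=O(\log(2/\eps)/\gamma^2)$.

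\paragraph{Large alphabets.}
If the alphabet may grow as the gap to capacity shrinks, explicit codes are well understood. Guruswami and Rudra \cite{GR08} reached capacity over polynomially large alphabets, and Guo and Ron-Zewi \cite{GR22} gave an algebraic construction in which the alphabet and the list both have constant size. The list size has since been made optimal \cite{CZ25,JMST25}, and polynomial in the inverse gap over alphabets of size exponential in a polynomial of it \cite{BCC26}. Approaching capacity over a \emph{fixed} alphabet is posed as an open problem in \cite{GR22}, and again in the recent survey \cite{KR26}.

\paragraph{Binary codes and the square-root barrier.}
Explicit binary codes are far from capacity when the noise is high. The Johnson bound gives $(\eps,\gamma,L)$-list decodability from relative distance $\frac12-\Theta(\eps\gamma^2)$, so Ta-Shma's codes \cite{Ta17} give rate $(\eps\gamma^2)^{2+o(1)}$. Concatenation also pays for $\eps$ twice, once in the outer code and once in the inner code.

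The exponent $2$ has been an obstacle even in the absence of errors. Guruswami \cite{Gur03} obtained rate $\Omega(\eps^2/\log(1/\eps))$ for erasures, and showed that linear codes need lists of size $\Omega(1/\eps)$. Guruswami and Indyk \cite{GI02} reached rate about $\eps^{1+1/t}$ for erasures, over an alphabet of size $2^t$. The closest work to ours is that of Ben-Aroya, Doron and Ta-Shma \cite{BDT20}, who obtained binary erasure codes of rate $\eps^{1+\delta}$ and list size $\poly\log(1/\eps)$ from a two-source extractor with constant error. Their construction needs $\eps$ to be polynomially small in $k$, so the rate tends to zero with the block length.

\subsection{Our results}

We show that the exponent of $\eps$ can be brought down to its optimal value at constant rate, in the presence of errors, and with a polynomial dependence on $\gamma$. Throughout, $\eps\in(0,1]$ and $\gamma\in(0,\frac12]$ are constants, and $\log$ is to base $2$. A family of codes is \emph{efficient} if it can be constructed, encoded and list decoded deterministically in time $O_{\eps,\gamma}(1)\cdot\poly(n)$.

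\begin{thm}\label{thm:main}
For every $\delta\in(0,\frac12]$ there is $A=\poly(1/\delta)$ such that for all $\eps,\gamma$ there is an efficient infinite family of binary codes of rate at least $\eps^{1+\delta}\gamma^{A}$ that are $(\eps,\gamma,\eps^{-\delta}\gamma^{-A})$-list decodable.
\end{thm}

Thus $\gamma$ may be as small as a fixed power of $\eps$, at an arbitrarily small cost in the exponent of the rate. For a fixed fraction of errors, both the rate and the list size are optimal up to polylogarithmic factors.

\begin{thm}\label{thm:polylog}
For every $\gamma$ there is $A=O(1/\gamma^2)$ such that for all $\eps$ there is an efficient infinite family of binary codes of rate $\Omega_\gamma\big(\eps/\log^{A}(3/\eps)\big)$ that are $\big(\eps,\gamma,O_\gamma(\log^{A}(3/\eps))\big)$-list decodable.
\end{thm}

By the lower bound of \cite{Gur03}, linear codes cannot have such short lists. Table~\ref{tab} compares the constructions.

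\begin{table}[ht]
\centering
\begin{tabular}{|m{3.7cm}|c|c|m{3.9cm}|}
\hline
\textbf{Code} & \textbf{Rate} & \textbf{List size} & \textbf{Notes}\\ \hline\hline
Random codes & $\Theta(\eps\gamma^2)$ & $O(\log(2/\eps)/\gamma^2)$ & Non-constructive\\ \hline\hline
\cite{Ta17} and Johnson bound & $(\eps\gamma^2)^{2+o(1)}$ & $\poly(1/\eps\gamma)$ & \\ \hline
Concatenation \cite{Gur03} & $\Omega(\eps^2/\log(1/\eps))$ & $O(1/\eps)$ & Erasures only\\ \hline
\cite{BDT20} & $\eps^{1+\delta}$ & $\poly\log(1/\eps)$ & Constant $\gamma$, $\eps\le k^{-\Omega(1)}$\\ \hline\hline
\textbf{Theorem \ref{thm:main}} & $\eps^{1+\delta}\gamma^{\poly(1/\delta)}$ & $\eps^{-\delta}\gamma^{-\poly(1/\delta)}$ & \\ \hline
\textbf{Theorem \ref{thm:polylog}} & $\eps/\poly\log(1/\eps)$ & $\poly\log(1/\eps)$ & Fixed $\gamma$\\ \hline
\end{tabular}
\caption{Binary codes that are list decodable from a $(1-\eps)$-fraction of erasures together with a $(\frac12-\gamma)$-fraction of errors in the remaining bits.}
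\label{tab}
\end{table}

These codes are also two-source extractors. Let $C$ be $(\eps,\gamma,L)$-list decodable. Let $X\in\{0,1\}^k$ and $Y\in[n]$ be independent, with min-entropies at least $\log(L/\gamma)$ and $\log\lceil\eps n\rceil$. Then $|\E\, C(X)_Y|\le3\gamma$. Indeed, by convexity we may take $Y$ uniform on a set $T$ of size at least $\eps n$, and then apply \eqref{eq:consistent} to the two words that are constant on $T$.

With $\gamma=\eps^{\delta/A}$, Theorem~\ref{thm:main} therefore gives error $\eps^{\Omega_\delta(1)}$ as soon as $Y$ has min-entropy $\log k+O(\delta)\log(n/k)$ and $X$ has min-entropy $O(\delta)\log(n/k)$. Small-bias arguments such as \cite{Raz05} need $Y$ to have min-entropy at least $\log k+\frac12\log(n/k)$. The extractors of \cite{CZ19,Li23,Li26} pass the analogous barrier for sources of equal length, and those of \cite{BDT20} pass it when $n/k$ is polynomial in $k$. Neither setting yields codes of constant rate.

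Our results fall short of capacity itself. They lose a subpolynomial factor in $\eps$, and the exponent of $\gamma$ is not optimal. In particular, for errors alone they do not improve on the rate $\Omega(\gamma^3)$ of \cite{GR08}.

\section{Techniques}\label{sec:tech}

Consider first a concatenated code. The positions are divided into \emph{clouds}, and each cloud carries an inner encoding of one \emph{block} of the outer codeword. The adversary may leave an $\eps$-fraction of every cloud, which forces the inner rate below $\eps$. He may instead leave an $\eps$-fraction of the clouds, which forces the outer rate below $\eps$.

To escape this, we take $t$ concatenated codes, called \emph{layers}, on the same positions. They have inner rate close to $\eps$, a much larger outer rate, and different partitions into clouds. The unerased set cannot be concentrated in few clouds in many layers at once. Outputting all $t$ bits at each position, in the spirit of the juxtaposed codes of \cite{GI02}, would thus work over a larger alphabet. The difficulty is to merge these bits into one. Their product hides each layer behind the others, while a function of a few layers can be attacked through those layers. Our solution has two ingredients.

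\subsection{Combiners}

For $z\in\{\pm1\}^t$ and $S\subseteq[t]$, write $z_S=\prod_{j\in S}z_j$.

\begin{defi}[Combiner]\label{def:comb}
Let $t\ge3$, $1\le K\le t$ and $\kappa>0$. A function $g:\{\pm1\}^t\to\{\pm1\}$ is a \emph{$(t,K,\kappa,\Lambda,\gamma)$-combiner} if there is a family $\cS$ of at most $\Lambda$ subsets of $[t]$, each of size at most $K$ and including $\emptyset$ and all singletons, and there are numbers $p_b(S)\in[-1,1]$ for $b\in\{\pm1\}$ and $S\in\cS$, such that for all $b$ and $z$:
\begin{enumerate}
\item $b\cdot g(z)\le\sum_{S\in\cS}p_b(S)z_S$.
\item $\sum_{S\in\cS,\,S\subseteq B}p_b(S)z_S\le\gamma$ for every $B\subseteq[t]$ with $|B|\le\kappa$.
\end{enumerate}
\end{defi}

The first condition bounds $\pm g$ by polynomials of degree $K$. The second says that these polynomials have mean at most $\gamma$ after any $\kappa$ inputs are fixed. We need $\kappa$ to be much larger than $K$, and we have two ways to arrange this.

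\begin{restatable}[Exact combiner]{lem}{exactcomb}\label{lem:exact}
Let $s\ge1$ be an integer and $m=\lceil\log(1/\gamma)\rceil$. There is a $(t,K,\kappa,\Lambda,\gamma)$-combiner with $t=m\cdot168^s$, $K=m\cdot84^s$, $\kappa=\frac m2\cdot105^s$ and $\Lambda=16^K$.
\end{restatable}

\begin{restatable}[Majority combiner]{lem}{majcomb}\label{lem:maj}
For every $\gamma$ there are $K=O(1/\gamma^2)$ and $c_\gamma>0$ such that, for all sufficiently large odd $t$, the majority of $t$ bits is a $(t,K,c_\gamma\sqrt t,(t+1)^K,\gamma)$-combiner.
\end{restatable}

Lemma~\ref{lem:exact} builds on a four-bit function of Ambainis \cite{Amb06}. O'Donnell, Sun, Tan, Wright and Zhao \cite{OST14} used that function to separate degree from minimum certificate size, and we need a version of this separation that controls the bias. Lemma~\ref{lem:maj} is a form of the fact that bounded independence fools majority \cite{DGJ10}. The idea of extracting a bit with a function that is both resilient and fooled by bounded independence is due to Viola \cite{Vio14} and to Chattopadhyay and Zuckerman \cite{CZ19}, and it also underlies \cite{BDT20}. Our task is to carry it out with only $O(k)$ positions.

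\subsection{Layered codes}

If the combined codeword correlates with the received word, then some monomial in the layers does too. So we need to decode products of up to $K$ layers. This can be done by brute force if the clouds of these layers tile common regions of constant size, which we call \emph{views}. At the same time, large sets of layers must have nearly independent clouds.

A partite high-dimensional expander provides both properties. We use one type of vertex for each monomial $S$. A view is the set of faces through a vertex. A cloud of layer $j$ is the set of faces that share their vertices of all types $S\ni j$. Each type then affects at most $K$ layers, so the layers behave like a read-$K$ family of random variables.

The decoder keeps a short list of candidate blocks for each cloud, and enlarges the lists until no view shows any correlation that they fail to explain. At that point the correlation of a consistent message must come from monomials all of whose blocks are listed. By the second property of a combiner, a noticeable fraction of the positions then have more than $\kappa$ listed layers. By the read-$K$ property, this forces a much larger fraction of all blocks to be listed, enough for the outer code to finish.

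\begin{restatable}[Codes from combiners]{thm}{layered}\label{thm:layered}
There is an absolute constant $c\ge1$ for which the following holds. Suppose that a $(t,K,\kappa,\Lambda,\gamma)$-combiner exists, and let
\[
\Gamma=\frac{\Lambda\log(3/\eps)}{\gamma}\cdot\Big(\frac{10\Lambda}{\eps\gamma}\Big)^{K/\kappa}.
\]
Then there is an efficient infinite family of binary codes of rate at least $\eps/\Gamma^c$ that are $(\eps,\gamma,\Gamma^c)$-list decodable.
\end{restatable}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\delta'=\delta/(2c)$, and let $s$ be the least positive integer with $2(4/5)^s\le\delta'$. Then $84^s=\poly(1/\delta)$. The combiner of Lemma~\ref{lem:exact} has $K/\kappa\le\delta'$ and $\Lambda\le\gamma^{-8\cdot84^s}$. Since $\log(3/\eps)=O(\eps^{-\delta'}/\delta')$ and $\gamma\le\frac12$,
\[
\Gamma\le\frac{10\Lambda^2}{\gamma^2}\cdot\log(3/\eps)\cdot\eps^{-\delta'}\le\eps^{-2\delta'}\gamma^{-\poly(1/\delta)}.
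\]
Hence $\Gamma^c\le\eps^{-\delta}\gamma^{-\poly(1/\delta)}$, and Theorem~\ref{thm:layered} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polylog}]
Use Lemma~\ref{lem:maj} with an odd $t=\Theta_\gamma(\log^2(3/\eps))$. If the implied constant is large enough, then $\kappa=c_\gamma\sqrt t\ge K\log\big(10(t+1)^K/(\eps\gamma)\big)$. The second factor in $\Gamma$ is then at most $2$. So $\Gamma=O_\gamma(\log^{2K+1}(3/\eps))$, and Theorem~\ref{thm:layered} applies.
\end{proof}

\paragraph{Open problems.}
\begin{enumerate}
\item Can the exponent of $\gamma$ in Theorem~\ref{thm:main} be made independent of $\delta$? For errors alone, can the rate $\gamma^3$ be improved by a polynomial factor?
\item Can rate $\Omega_\gamma(\eps)$ be reached explicitly?
\item Our running time has an enormous constant factor, which comes from exhaustive search inside views. Can it be made polynomial in $1/\eps$ and $1/\gamma$?
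\end{enumerate}

\paragraph{Organization.}
Section~\ref{sec:comb} constructs the two combiners. Section~\ref{sec:hdx} gives the required background on high-dimensional expanders and proves a tail bound for them. Section~\ref{sec:code} proves Theorem~\ref{thm:layered}. The outer code is described in Appendix~\ref{sec:outer}.

\section{Explicit combiners}\label{sec:comb}

\subsection{The exact combiner}

\exactcomb*

The building block is
\[
f(z_1,z_2,z_3,z_4)=\tfrac12(z_1z_2+z_2z_3+z_3z_4-z_1z_4).
\]
It is the majority of $z_1z_2$, $z_2z_3$ and $z_3z_4$, so it takes values in $\{\pm1\}$. Let $h_0$ be a single variable. Let $h_{i+1}$ be the product of $42$ copies of $f(h_i,h_i,h_i,h_i)$, where all $168$ copies of $h_i$ use disjoint variables. Then $h_i$ has $168^i$ variables and degree at most $84^i$. The \emph{bias} of a function is the absolute value of its mean over its unfixed variables.

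\begin{claim}\label{clm:bias}
After fewer than $105^i$ variables are fixed, $h_i$ has bias at most $\frac14$.
\end{claim}

\begin{proof}
This is clear for $i=0$. Suppose that fewer than $105^{i+1}=35\cdot3\cdot105^i$ variables of $h_{i+1}$ are fixed. Then at least $8$ of the $42$ factors have fewer than $3\cdot105^i$ fixed variables. In such a factor, at least two of the four copies of $h_i$ have fewer than $105^i$ fixed variables, and so have bias at most $\frac14$.

The four copies are independent, so the mean of the factor is $f$ evaluated at their means. The monomials of $f$ are the edges of a $4$-cycle. If the two copies of small bias are adjacent on it, the bias of the factor is at most $\frac12(\frac1{16}+\frac14+\frac14+1)<\frac45$. If they are opposite, it is at most $\frac12$. Hence $h_{i+1}$ has bias at most $(\frac45)^8<\frac14$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exact}]
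Let $g$ be the product of $m$ copies of $h_s$ on disjoint variables, and let $p_b(S)$ be the coefficient of $z_S$ in $b\cdot g$. These coefficients lie in $[-1,1]$, and the first condition of Definition~\ref{def:comb} holds with equality.

The sum in the second condition is the mean of $b\cdot g$ after the variables in $B$ are fixed. If $|B|\le\kappa$, then at least $m/2$ copies of $h_s$ have fewer than $105^s$ fixed variables. By Claim~\ref{clm:bias}, the bias is at most $4^{-m/2}\le\gamma$.

Finally, the property of having degree at most $D$ and at most $4^{D-1}$ monomials holds for $h_0$ with $D=1$. It is preserved by applying $f$, where $D$ doubles, and by products, where the values of $D$ add. So $g$ has at most $4^{K-1}$ monomials. Since $t\le K^2$, adding $\emptyset$ and the singletons gives at most $16^K$ sets.
\end{proof}

\subsection{The majority combiner}

\majcomb*

\begin{proof}
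Let $Z$ be a standard Gaussian and $r=\lceil16/\gamma^2\rceil$. The Gauss quadrature for $Z$ with $2r+1$ nodes is exact up to degree $4r+1$. It is symmetric, and it has a node at $0$ of weight
\[
\omega=\Big(\sum_{i=0}^r\binom{2i}{i}4^{-i}\Big)^{-1}\le\frac2{\sqrt r}\le\frac\gamma2 .
\]
The Markov--Stieltjes construction \cite[\S3.411]{Sze75} gives a polynomial of degree at most $K:=4r$ that is at least the indicator function of $[0,\infty)$ everywhere, and equals it at all nodes. Let $Q$ be twice this polynomial minus $1$. Then $Q\ge-1$ everywhere, $Q\ge1$ on $[0,\infty)$, and $\E\,Q(Z)=\omega$.

Let $\cS$ consist of all sets of size at most $K$. Let $p_b(S)$ be the coefficient of $z_S$ in the multilinear expansion of $Q\big(b\sum_jz_j/\sqrt t\big)$. The first condition of Definition~\ref{def:comb} is then immediate.

The coefficient of $z_S$ in $(\sum_jz_j)^e$ counts the sequences in $[t]^e$ in which exactly the elements of $S$ occur an odd number of times. Such a sequence uses at most $(e-|S|)/2$ elements outside $S$, so there are at most $e^et^{(e-|S|)/2}$ of them. Therefore $|p_b(S)|\le a\,t^{-|S|/2}$ for some $a\ge1$ that depends only on $\gamma$. Moreover $p_b(\emptyset)\to\E\,Q(Z)=\omega$ as $t\to\infty$, by convergence of moments. So for large $t$ all coefficients lie in $[-1,1]$, and $p_b(\emptyset)\le\frac34\gamma$.

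Put $c_\gamma=\gamma/(8a)$. If $|B|\le c_\gamma\sqrt t$, then
\[
\sum_{S\in\cS,\ \emptyset\ne S\subseteq B}|p_b(S)|\le a\sum_{i\ge1}c_\gamma^{\,i}\le\frac\gamma4,
\]
which gives the second condition.
\end{proof}

\section{Preliminaries on high-dimensional expanders}\label{sec:hdx}

\paragraph{Partite complexes.}
We identify a $d$-partite complex with its set of maximal faces $\Omega\subseteq X_1\times\dots\times X_d$, which we simply call \emph{faces}. The elements of $X_r$ are the \emph{vertices of type $r$}. Below, $\sigma$ is a uniformly random face, and $\sigma_J$ is its restriction to $J\subseteq[d]$. Following Gur, Lifshitz and Liu \cite{GLL22}, we call $\Omega$ a \emph{$\lambda$-product} if for all $J\subseteq[d]$, all distinct $r,r'\notin J$, and all real functions $h$ of $\sigma_{J\cup\{r\}}$,
\begin{equation}\label{eq:product}
\big\|\E[h\mid\sigma_{J\cup\{r'\}}]-\E[h\mid\sigma_J]\big\|_2\le\lambda\|h\|_2 .
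\end{equation}

\paragraph{The Kaufman--Oppenheim complexes.}
We use the coset complexes of the groups $\mathrm{SL}_d(\mathbb F_p[X]/(X^s))$, with a fixed large prime $p$ and growing $s$.

\begin{thm}[\cite{KO18}; see also \cite{HS19}]\label{thm:KO}
For all $d\ge3$ and $\lambda'>0$ there are an integer $\Delta$ and $d$-partite complexes $\Omega_1,\Omega_2,\dots$ with the following properties.
\begin{enumerate}
\item $|\Omega_s|<|\Omega_{s+1}|\le\Delta|\Omega_s|$, and $\Omega_s$ can be constructed in time $\poly(|\Omega_s|)$.
\item Every vertex lies in at most $\Delta$ faces.
\item With the weights induced by the uniform distribution on faces, the graph of every link with at least two types, including the link of the empty set, has second largest normalized eigenvalue at most $\lambda'$.
\end{enumerate}
\end{thm}

These complexes are $d\lambda'$-products. To see this, fix $\sigma_J$ and work in its link, which has $d'=d-|J|$ types. Let $u$ and $u'$ be functions of the vertices of types $r$ and $r'$, each with mean $0$ and variance $1$. The function that equals $u$ on type $r$, $u'$ on type $r'$ and $0$ elsewhere has mean $0$ and Rayleigh quotient $\E[uu']/(d'-1)$. So $\E[uu']\le d\lambda'$. This gives \eqref{eq:product} for each value of $\sigma_J$, and hence on average.

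\subsection{A tail bound for read-$K$ families}

The next lemma is an approximate form of Finner's inequality \cite{Fin92}, and its proof follows his. See \cite{DH24} for other concentration inequalities on high-dimensional expanders.

\begin{lem}\label{lem:finner}
Let $\Omega$ be a $d$-partite $\lambda$-product. Let $I_1,\dots,I_t\subseteq[d]$ be such that each $r\in[d]$ lies in at most $K$ of them. If $f_j:\Omega\to[1,F]$ depends only on $\sigma_{I_j}$ for each $j$, then
\[
\E\prod_{j=1}^tf_j\le\prod_{j=1}^t\big(\E f_j^K\big)^{1/K}+d^2F^{t+K}\lambda .
\]
\end{lem}

\begin{proof}
For $0\le r\le d$, put $h_{j,r}=\E[f_j^K\mid\sigma_{I_j\cap[r]}]\in[1,F^K]$ and $\Phi_r=\E\prod_jh_{j,r}^{1/K}$. Then $\Phi_d$ is the left-hand side, and $\Phi_0$ is the product on the right. It suffices to show that $\Phi_r\le\Phi_{r-1}+dF^{t+K}\lambda$.

If $r\notin I_j$, then $h_{j,r}=h_{j,r-1}$ is determined by $\sigma_{[r-1]}$. For the at most $K$ indices with $r\in I_j$, let $\tilde h_j=\E[h_{j,r}\mid\sigma_{[r-1]}]$. H\"older's inequality, conditioned on $\sigma_{[r-1]}$, gives
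\begin{equation}\label{eq:holder}
\Phi_r\le\E\Big[\prod_{j:\,r\in I_j}\tilde h_j^{1/K}\prod_{j:\,r\notin I_j}h_{j,r-1}^{1/K}\Big].
\end{equation}

Fix $j$ with $r\in I_j$, and let $J=I_j\cap[r-1]$. Then $h_{j,r}$ is a function of $\sigma_{J\cup\{r\}}$, and $h_{j,r-1}=\E[h_{j,r}\mid\sigma_J]$. Add the elements of $[r-1]\setminus J$ to the conditioning one at a time, and apply \eqref{eq:product} at each step. This gives $\|\tilde h_j-h_{j,r-1}\|_2\le d\lambda F^K$.

The map $x\mapsto x^{1/K}$ is $\frac1K$-Lipschitz on $[1,\infty)$, and every factor in \eqref{eq:holder} lies in $[1,F]$. So replacing each $\tilde h_j$ by $h_{j,r-1}$ changes the right-hand side of \eqref{eq:holder} by at most $K\cdot\frac1K\cdot d\lambda F^K\cdot F^{t}$, and turns it into $\Phi_{r-1}$.
\end{proof}

\begin{cor}\label{cor:tail}
In the setting of Lemma~\ref{lem:finner}, let $\beta\in(0,1)$ and $\lambda\le\beta^{(t+K)/K}/d^2$. Let $A_1,\dots,A_t$ be events such that $A_j$ depends only on $\sigma_{I_j}$ and $\sum_j\Pr[A_j]\le\beta$. Then for every $\kappa>0$, the probability that more than $\kappa$ of the events occur is at most $4\beta^{\kappa/K}$.
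\end{cor}

\begin{proof}
Let $f_j$ equal $F=\beta^{-1/K}$ on $A_j$ and $1$ elsewhere. Then $\E f_j^K\le1+\Pr[A_j]/\beta$. By Lemma~\ref{lem:finner}, $\E\prod_jf_j\le e^{1/K}+1<4$. Now apply Markov's inequality.
\end{proof}

\section{Layered codes}\label{sec:code}

In this section we prove Theorem~\ref{thm:layered}, which we recall.

\layered*

Fix a combiner $g$, with its family $\cS$ and coefficients $p_b(S)$. Note that $t\le\Lambda$. Set
\[
\eta=\frac{\gamma}{4\Lambda},\qquad
\ell=\Big\lceil\frac{8\ln(3/\eps)}{\eta^2}\Big\rceil,\qquad
\beta=\Big(\frac{\eps\gamma}{10\Lambda}\Big)^{K/\kappa},\qquad
\theta=\frac{\beta}{2t}.
\]
The outer code comes from the following consequence of \cite{GR22}, which is proved in Appendix~\ref{sec:outer}.

\begin{restatable}{lem}{outercode}\label{lem:outer}
Let $\theta\in(0,1)$, let $\ell'\ge1$ be an integer, and put $\xi=\theta/\ell'$. There is an infinite family of codes $C_\out\subseteq\Sigma^N$ of rate at least $\xi^2/4$, over an alphabet that depends only on $\xi$, with the following property. Given sets $S_1,\dots,S_N\subseteq\Sigma$ of size at most $\ell'$, one can find a list of at most $2\ell'/\xi$ messages that includes every message whose $i$-th codeword symbol lies in $S_i$ for at least $\theta N$ indices $i$. Encoding and decoding take deterministic time $O_{\theta,\ell'}(1)\cdot\poly(N)$.
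\end{restatable}

We use it with the above $\theta$ and with $\ell'=\ell\Lambda$, taking $\Lambda$ to be an integer without loss of generality.

Let $d=|\cS|-1\ge3$, and identify the types $1,\dots,d$ with the nonempty sets in $\cS$. For $j\in[t]$, let $I_j=\{S\in\cS:j\in S\}$. Each type lies in at most $K$ of the sets $I_j$. Take the complexes of Theorem~\ref{thm:KO} with $\lambda'=\beta^{(t+K)/K}/d^3$, so that Corollary~\ref{cor:tail} applies to them. Let $\Delta$ be the constant given by that theorem.

\subsection{The inner table}

All layers are encoded with one table of constant size. For an integer $H\ge1$, put
\[
M=\Big\lceil\frac{8KH\log|\Sigma|}{\eta^2\eps}\Big\rceil .
\]
A \emph{block} is a sequence of at most $\Delta$ elements of $\Sigma^H$. A \emph{table} $G$ assigns a sign $G(j,u,i,v)\in\{\pm1\}$ to every layer $j\in[t]$, \emph{label} $u\in[d\Delta]$, index $i\in[M]$ and block $v$.

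We first describe what the decoder can encounter inside one view. A \emph{shape} consists of a nonempty $S\in\cS$, a nonempty set $U$ of at most $\Delta$ labels, and a partition of $U$ for each $j\in S$. The number $N_{\rm sh}$ of shapes does not depend on $H$.

A \emph{filling} $\phi$ of a shape assigns an element of $\Sigma^H$ to each pair $(u,j)\in U\times S$. Let $\phi_j[u]$ be the block formed by the elements assigned to the pairs $(u',j)$, where $u'$ runs in increasing order over the part of the $j$-th partition that contains $u$. For $V\subseteq U$ and $w\in\{+1,-1,\bot\}^{U\times[M]}$, define
\[
\score(\phi,V,w)=\sum_{\substack{(u,i)\in V\times[M]\\ w(u,i)\ne\bot}}p_{w(u,i)}(S)\prod_{j\in S}G(j,u,i,\phi_j[u]).
\]
Let $|w|$ be the number of unerased entries of $w$. We call the pair $(\phi,V)$ \emph{heavy} for $w$ if
\[
\score(\phi,V,w)>\eta\,\big(|w|+\eps M|U|\big).
\]
A sequence $(\phi^1,V^1),\dots,(\phi^\ell,V^\ell)$ is \emph{fresh} if for every $r$ and every $u\in V^r$ there is $j\in S$ such that $\phi^r_j[u]$ differs from all of $\phi^1_j[u],\dots,\phi^{r-1}_j[u]$.

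\begin{lem}\label{lem:table}
If $H\ge H_0:=\lceil\ln N_{\rm sh}\rceil+1$, then there is a table for which no shape and no $w$ admit a fresh sequence of $\ell$ heavy pairs.
\end{lem}

\begin{proof}
Choose $G$ uniformly at random. Fix a shape, a word $w$ and a fresh sequence. Put $D=M|U|$ and $a=\ell\eta^2/2\ge4\ln(3/\eps)$.

The sum of the $\ell$ scores has at most $\ell|w|$ terms, indexed by triples $(r,u,i)$. Each term is a number in $[-1,1]$ times a product of table entries. These products are independent uniform signs. Indeed, different pairs $(u,i)$ use disjoint sets of entries. For a fixed $(u,i)$, freshness says that the product in round $r$ contains an entry that was not used in any earlier round.

If $|w|=0$, no pair is heavy. Otherwise Hoeffding's inequality bounds the probability that all $\ell$ pairs are heavy by
\[
\exp\Big(-\frac{\ell^2\eta^2(|w|+\eps D)^2}{2\ell|w|}\Big)\le e^{-a|w|}\,e^{-a\eps D}.
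\]
We now sum over $w$ and over sequences. First,
\[
\sum_we^{-a|w|}=(1+2e^{-a})^D\le e^{\eps D}.
\]
Second, by the choice of $M$, the number of sequences is at most
\[
\big(|\Sigma|^{KH|U|}\,2^{|U|}\big)^\ell\le\exp\big(2\ell|U|KH\log|\Sigma|\big)\le e^{a\eps D/2}.
\]
As $a\ge4$, a given shape fails with probability at most $e^{(1-a/2)\eps D}\le e^{-\eps M}\le e^{-H}<1/N_{\rm sh}$. A union bound over the shapes completes the proof.
\end{proof}

\subsection{The code}

Let $C_\out\subseteq\Sigma^N$ be a sufficiently long code from Lemma~\ref{lem:outer}. Let $\Omega$ be the largest of our complexes with $t|\Omega|H_0\le N$, and put $H=\lfloor N/(t|\Omega|)\rfloor$. Then $H_0\le H\le\Delta H_0$ and $t|\Omega|H\ge N/2$. Since $H$ is bounded, a table $G$ as in Lemma~\ref{lem:table} can be found by exhaustive search in constant time.

\paragraph{Views and clouds.}
For a type $S$, an \emph{$S$-view} is the set of all faces that contain a given vertex of type $S$. A \emph{$j$-cloud} is the set of all faces with a given value of $\sigma_{I_j}$. If $j\in S$, then every $S$-view is a disjoint union of $j$-clouds. Views and clouds have at most $\Delta$ faces.

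Each face shares a view with fewer than $d\Delta$ other faces. So we can greedily choose labels $\nu(\sigma)\in[d\Delta]$ that are distinct within every view. Through these labels, an $S$-view together with its partitions into $j$-clouds, $j\in S$, is identified with a shape.

\paragraph{Encoding.}
Identify $\{0,1\}^k$, for $k=\lfloor\log|C_\out|\rfloor$, with a set of messages of $C_\out$. Divide the first $t|\Omega|H$ coordinates of $C_\out$ into \emph{slots} of $H$ coordinates each, one slot for every pair $(\sigma,j)\in\Omega\times[t]$.

Given a message $x$, fill the slots with its outer codeword. The \emph{block of $x$} at a $j$-cloud consists of the contents of the slots $(\sigma,j)$, with $\sigma$ running over the cloud in order of labels. Write $x_j[\sigma]$ for the block of $x$ at the $j$-cloud of $\sigma$. The positions of our code are the pairs $y=(\sigma,i)\in\Omega\times[M]$, and
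\[
C(x)_y=g\big(z_1(y),\dots,z_t(y)\big),\qquad\text{where }z_j(y)=G\big(j,\nu(\sigma),i,x_j[\sigma]\big).
\]

\paragraph{Rate.}
We have $n=|\Omega|M\le9|\Omega|KH\log|\Sigma|/(\eta^2\eps)$ and $k\ge\frac18\xi^2\,t|\Omega|H\log|\Sigma|$. Since $K\le t$, the rate is at least $\eps\,\xi^2\eta^2/72$. Here $1/\eta$, $\ell'$ and $1/\xi=2t\ell\Lambda/\beta$ are all at most $\Gamma^{O(1)}$. So the rate is at least $\eps/\Gamma^{O(1)}$.

\subsection{List decoding}

Let $w$ be a received word, and let $T=T(w)$ satisfy $|T|\ge\eps n$. For every $j$, the decoder maintains a list of blocks for each $j$-cloud, initially empty. Write $\cL_j(\sigma)$ for the list of the $j$-cloud of $\sigma$. For a filling $\phi$ of an $S$-view, let $V(\phi)$ be the set of faces $\sigma$ of the view for which $\phi_j[\sigma]\notin\cL_j(\sigma)$ for some $j\in S$. Here we identify the faces of a view with their labels.

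\begin{enumerate}
\item While there are an $S$-view and a filling $\phi$ of it such that $(\phi,V(\phi))$ is heavy for the restriction of $w$ to the view, \emph{select} this view. That is, add $\phi_j[\sigma]$ to $\cL_j(\sigma)$ for all $j\in S$ and all $\sigma$ in the view.
\item For each outer coordinate in a slot $(\sigma,j)$, form the set of values that it takes in the blocks of $\cL_j(\sigma)$. Use the empty set for the coordinates outside all slots. Run the algorithm of Lemma~\ref{lem:outer} on these sets, and output those resulting messages that are $\gamma$-consistent with $w$.
\end{enumerate}

\begin{claim}\label{clm:stop}
Every view is selected fewer than $\ell$ times, and every list has size at most $\ell\Lambda$.
\end{claim}

\begin{proof}
When a view is selected, the blocks of its earlier fillings are already in the lists. So the pairs $(\phi,V(\phi))$ chosen at this view form a fresh sequence of heavy pairs, and Lemma~\ref{lem:table} bounds its length. The list of a $j$-cloud is changed only by the one $S$-view that contains it, for each $S\ni j$. Each selection adds at most one block to it.
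\end{proof}

There are $O(n)$ views, and each has a constant number of fillings. So the first step takes time $O(n^2)$. The sets in the second step have size at most $\ell'$, and so the output has at most $2\ell'/\xi\le\Gamma^{O(1)}$ messages.

It remains to show that every $\gamma$-consistent message $x$ is output. Fix such an $x$. With the lists as they are at the end of the first step, let
\[
B(\sigma)=\{j\in[t]:x_j[\sigma]\in\cL_j(\sigma)\}.
\]
For a position $y=(\sigma,i)$, write $B(y)=B(\sigma)$ and $z_S(y)=\prod_{j\in S}z_j(y)$.

\begin{claim}\label{clm:many}
At least an $\eps\gamma/(2\Lambda)$-fraction of the faces $\sigma$ have $|B(\sigma)|>\kappa$.
\end{claim}

\begin{proof}
Fix a nonempty $S\in\cS$. The message $x$ induces a filling $\phi$ of each $S$-view, and $V(\phi)$ consists of the faces of the view with $S\not\subseteq B(\sigma)$. None of these pairs is heavy, because the first step has ended. The $S$-views partition $\Omega$, so summing over them gives
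\begin{equation}\label{eq:light}
\sum_{y\in T:\ S\not\subseteq B(y)}p_{w_y}(S)\,z_S(y)\le\eta(|T|+\eps n)\le2\eta|T| .
\end{equation}
By \eqref{eq:consistent}, the first property of a combiner, and \eqref{eq:light},
\[
2\gamma|T|\le\sum_{y\in T}\sum_{S\in\cS}p_{w_y}(S)z_S(y)\le2\eta\Lambda|T|+\sum_{y\in T}\ \sum_{S\in\cS,\ S\subseteq B(y)}p_{w_y}(S)z_S(y).
\]
The last inner sum is always at most $\Lambda$. By the second property of a combiner, it is at most $\gamma$ when $|B(y)|\le\kappa$. Since $2\eta\Lambda=\gamma/2$, we obtain
\[
\Lambda\cdot\big|\{y\in T:|B(y)|>\kappa\}\big|\ge\frac\gamma2|T|\ge\frac{\eps\gamma}2\,n .
\]
Every face carries $M$ positions, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:layered}]
The event $j\in B(\sigma)$ depends only on the $j$-cloud of $\sigma$, that is, on $\sigma_{I_j}$. Suppose that $\sum_j\Pr[j\in B(\sigma)]\le\beta$. Then Corollary~\ref{cor:tail} gives
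\[
\Pr\big[|B(\sigma)|>\kappa\big]\le4\beta^{\kappa/K}=\frac{2\eps\gamma}{5\Lambda},
\]
which contradicts Claim~\ref{clm:many}.

Hence more than a $\beta/t$-fraction of the slots $(\sigma,j)$ have $j\in B(\sigma)$. For every coordinate in such a slot, the symbol of the outer codeword of $x$ belongs to the set formed in the second step. The slots cover at least half of the outer coordinates, so this happens for at least $\theta N$ coordinates. By Lemma~\ref{lem:outer}, the decoder outputs $x$. The bounds on the rate, the list size and the running time were established above.
\end{proof}

\begin{rem}
List decodability implies that at most $\Gamma^c$ messages share an encoding. If an injective encoding is wanted, shorten the message so that $k\le\eps\gamma n$ and append it to the codeword. A word with at least a $2\eps$-fraction of unerased positions, and a message that is $2\gamma$-consistent with it, still satisfy $|T|\ge\eps n$ and \eqref{eq:consistent} on the first $n$ positions. So this changes $\eps$ and $\gamma$ only by a factor of $2$.
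\end{rem}

\appendix

\section{The outer code}\label{sec:outer}

We use the following result. The bound on the distance holds because the codes of \cite[Theorem~1.1]{GR22} are subcodes of the algebraic-geometric codes of \cite[Theorem~6.2]{GR22}.

\begin{thm}[\cite{GR22}]\label{thm:GR}
For all $R,\alpha>0$ with $R+\alpha<1$, there is an infinite family of codes of rate at least $R$ and relative distance at least $1-R-\alpha$, over an alphabet of size $(1/\alpha)^{O(1/\alpha^2)}$. The codes can be encoded, and list decoded from a $(1-R-\alpha)$-fraction of errors, in deterministic time $\exp(\poly(1/\alpha))\cdot\poly(N)$, where $N$ is the block length.
\end{thm}

\outercode*

\begin{proof}
Apply Theorem~\ref{thm:GR} with $R=\alpha=\xi^2/4$. Form $\ell'$ words, the $r$-th of which has the $r$-th element of $S_i$ in coordinate $i$, or an arbitrary symbol if there is no such element. A codeword whose symbols lie in $\theta N$ of the sets agrees with one of these words in at least $\xi N$ coordinates. List decode each word, and keep the codewords that agree with it in at least $\xi N$ coordinates. Since $\xi\ge R+\alpha$, all such codewords are found.

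Suppose that $L\ge1$ codewords are kept for one word, and let $\mu\ge\xi$ be their average relative agreement with it. Two distinct codewords agree in at most a $\xi^2/2$-fraction of the coordinates. Applying the Cauchy--Schwarz inequality to the number of kept codewords that agree with the word at a random coordinate gives
\[
(L\mu)^2\le L\mu+L^2\xi^2/2\le L\mu+(L\mu)^2/2 .
\]
So $L\le2/\xi$, and at most $2\ell'/\xi$ messages are kept in total.
\end{proof}

\end{document}
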